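# The Adaptive Complexity of Sparse Recovery

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine, up to an absolute constant and for all values of the parameters, the number of adaptive linear measurements needed for $\ell_2/\ell_2$ recovery of an approximately $k$-sparse vector in $\mathbb R^n$. For constant accuracy, the best previous bounds were $O(k\log\log(n/k))$ and $\Omega(k+\log\log n)$. Neither is tight in general. In particular, $O(k)$ measurements suffice, with no dependence on the dimension, if and only if $k\ge(\log n)^{\Omega(1)}$. The algorithm superposes many searches in each measurement and decodes them after a delay. The matching lower bound holds with unlimited adaptivity.

## 1. Introduction

An adaptive algorithm accesses an unknown $x\in\mathbb R^n$ through exact measurements $\langle v_1,x\rangle,\dots,\langle v_m,x\rangle$. Each $v_t\in\mathbb R^n$ may depend on earlier answers and on random coins. Write $\|\cdot\|$ for the Euclidean norm, $\log$ for the base-two logarithm, and $x_{-k}$ for $x$ with its $k$ largest entries in absolute value set to zero.

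Let $m^*(n,k,\varepsilon)$ be the least $m$ for which some algorithm, on every $x$, outputs with probability at least $2/3$ a vector $\hat x$ satisfying
$$\|x-\hat x\|\le(1+\varepsilon)\|x_{-k}\|.$$

### Previous results

Without adaptivity, the answer is $\Theta((k/\varepsilon)\log(n/k))$ in the usual parameter range [GLPS12, PW11]. Indyk, Price and Woodruff [IPW11] showed that $O((k/\varepsilon)\log\log(\varepsilon n/k))$ adaptive measurements suffice. Nakos, Shi, Woodruff and Zhang [NSWZ18] improved this to
$$O\big(k\log\log(n/k)+(k/\varepsilon)\log\log(1/\varepsilon)\big).$$

The best lower bound, for $\varepsilon$ not too small, was $\Omega(k/\varepsilon+\log\log n)$. Its first term is due to Arias-Castro, Candès and Davenport [ACD13], and its second to Price and Woodruff [PW13].

Kamath and Price [KP19] proved a lower bound that multiplies the dependences on $k$ and $n$ when the number $T$ of rounds is constant. (A *round* is a batch of measurements determined by the answers to earlier batches.) Their bound is $\Omega(k\log^{1/T}(n/k))$, for $\log k<\log^{1/T}(n/k)$. The gap for unlimited adaptivity remained open. The same $\log\log$ factor appears in information-based complexity, where adaptive lower bounds are singled out as a challenge [KW26].

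### New results

For $n\ge4$, define
$$\Phi(k,n)=\frac{\rho}{\log(2+\min\{k,\rho\})},\qquad\text{where }\rho=\frac{\log\log n}{\log (2k)}.$$

**Theorem 1.** For all $n\ge4$, $1\le k\le n$ and $0<\varepsilon\le1$,
$$m^*(n,k,\varepsilon)=\Theta\Big(\min\Big\{\frac k\varepsilon,\sqrt{kn}\Big\}+k\,\Phi(k,n)\Big),$$
with absolute implied constants.

For constant $\varepsilon$, this gives the following values.

| Sparsity | Optimal number of measurements |
|---|---|
| $k=O(1)$ | $\Theta(\log\log n)$, previously known |
| $2\le k\le(\log\log n)^{O(1)}$ | $\Theta(k\log\log n/\log^2k)$ |
| $k\ge(\log n)^{\Omega(1)}$ | $\Theta(k)$ |

Theorem 1 rests on the next two results.

**Theorem 2.** There is an algorithm that makes $O(k/\varepsilon+k\Phi(k,n))$ measurements and, with probability at least $0.9$, outputs a $k$-sparse $\hat x$ with $\|x-\hat x\|\le(1+\varepsilon)\|x_{-k}\|$.

**Theorem 3.** Let $1\le k,C\le\exp((\ln n)^{1/3})$ and $1\le T\le\infty$. Suppose that an algorithm uses at most $T$ rounds and, on every $x$, achieves $\|x-\hat x\|\le C\|x_{-k}\|$ with probability at least $2/3$. Then its number of measurements is
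$$\Omega\Big(\frac{k\rho_T}{\log(2+\min\{k,\rho_T\})}\Big),\qquad\text{where }\rho_T=\frac{\log\log n}{\log(2\min\{k,T\})}.$$

In this range of $k$, achieving $O(k)$ measurements therefore requires $(\log n)^{\Omega(1)}$ rounds. Algorithms with $(\log\log n)^{O(1)}$ rounds, including those cited above, need $\Omega(k\log\log n/(\log\log\log n)^2)$ measurements.

### The ideas

The search of [IPW11] rests on one observation. Once a heavy coordinate is confined to a random $2^{-L}$ fraction of the coordinates, the signal-to-noise ratio is $2^{\Omega(L)}$. Two more measurements then reveal $\Omega(L)$ further bits of its location.

Searches with very different values of $L$ use different ranges of digits. We add them in a single measurement, as in superposition coding [Cov72]. The obstacle is that a heavy value is an unknown real number, whose unknown digits mask all less advanced searches. But that value is learned later, and it can then be subtracted from old measurements. The waiting times double from level to level, so $k$ searches can fill a pipeline of depth $\Theta(\log k)$. The second logarithmic saving comes from sharing the measurements that carry location information among all levels.

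The lower bound shows that this masking is unavoidable. We give the heavy coordinates Gaussian values and show that the algorithm must refine a typical value many times. A rank argument shows that any $\ell$ consecutive measurements can refine only $O(\ell)$ values. Counting over dyadic intervals finishes the proof.

## 2. A pipeline of searches

We will use the following moment bounds. Let $\|z\|\le\sigma$ and $\|z\|_\infty\le\tau$. Partition the indices into random cells so that any two share a cell with probability at most $\delta$. Let $c_i\in[-1,1]$ be random weights, and let $s_i$ be uniform signs, independent of each other and of everything else. For a cell $S$, put $Z_S=\sum_{i\in S}s_ic_iz_i$. Expanding the powers gives
$$\mathbb E\sum_S Z_S^2\le\sigma^2,\qquad \mathbb E\sum_S Z_S^4\le\tau^2\sigma^2+3\delta\sigma^4.\tag{1}$$

A *block* is a set of coordinates. A coordinate $i$ is *$q$-dominant* in its block if $x_i\neq0$ and $|x_i|$ is at least $q^2$ times the norm of the rest of the block.

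**Proposition 4.** Let $K\ge64$, $q\ge5000K$ and $p,H\ge1$ be integers with $K^{pH}\ge\log N$. Given $b$ disjoint blocks of size at most $N$, there is an algorithm with the following properties.

- It returns at most one coordinate per block, together with its exact value.
- Each $q$-dominant coordinate is returned with probability at least $1-1/q$, whatever the other blocks contain.
- The expected number of measurements is $O((K+p)b+Kp2^H)$, with an absolute constant.

### 2.1 The algorithm

Put $R=pH$, $d=80K$ and $q_r=q^{K^r}$. We use the following estimates, valid for $r\ge1$, without further comment:
$$\max\{r,d+1,5000\}\le q_{r-1}\le q_r^{1/64},\qquad \sum_{r'>r}q_{r'}^{-1/6}\le q_r^{-1}.$$

**Preparation.** Do the following independently for each block. Measure the block against a standard Gaussian vector, and let $\nu$ be the absolute value of the answer. If $\nu=0$, drop the block. Almost surely this happens only if the block is zero.

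Otherwise put $u_i=s_ix_i/\nu$, with independent uniform signs $s_i$. Then $\|u\|$ is distributed as $1/|N(0,1)|$. For $0\le r\le R$, give each index an independent uniform *label*
$$c_r(i)\in\{1/q_r,2/q_r,\dots,1\}^d.$$

An *$r$-cell* is a class of indices in the block that agree in $c_0,\dots,c_{r-1}$. For $1\le r\le R+1$, two indices share an $r$-cell with probability at most $q_{r-1}^{-d}=q_r^{-80}$. The *leader* of a cell is its index with largest $|u_i|$, with ties going to the smallest index. For an $r$-cell $S$, define the linear functions of $x$
$$a(S)=\sum_{i\in S}u_i\in\mathbb R,\qquad f_r(S)=\sum_{i\in S}u_ic_r(i)\in\mathbb R^d.$$

Each block will choose nested cells $S_0\supseteq S_1\supseteq\cdots$, where $S_0$ is the whole block. To choose $S_1$, measure $a(S_0)$ and $f_0(S_0)$. Among the labels $c_0(i)$ present, take a label $c$ minimizing $\|f_0(S_0)-a(S_0)c\|_\infty$. Let $S_1$ consist of the indices with that label.

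**Timetable.** Divide the *levels* $1,\dots,R$ into $p$ *lanes* of $H$ consecutive levels. The last level $e(r)=H\lceil r/H\rceil$ of the lane containing $r$ is its *checkpoint*.

Time proceeds in *ticks*. Block $j\in[b]$ enters level 1 at tick $j$. It passes through the levels in order, spending $2^{e(r)-r}$ ticks at level $r$. It is scheduled to *write* at the first of these ticks and to *read* at the last.

The timetable is deterministic. It remains defined for dropped blocks, but only *live* (not dropped) blocks act. At each tick and level, at most one block is scheduled to write and at most one to read. In the sums below, a symbol indexed by a level refers to the block that contributes the term at that level.

**One tick** consists of four steps.

1. *Write.* In each lane, make one measurement
$$Y=\sum_r q_r^7\,a(S_r),$$
summed over the live blocks that write at non-checkpoint levels of the lane. Omit the measurement if there are none. For a live block at a checkpoint $r$, measure $a(S_r)$ separately.

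2. *Read.* Each live block that reads at level $r$ computes an estimate $\hat a_r$. At a checkpoint, $\hat a_r=a(S_r)$. Otherwise, take the measurement $Y$ into which the block wrote at this level, and set
$$\hat a_r=q_r^{-7}\Big(Y-\sum_{r'>r}q_{r'}^7\tilde a_{r'}\Big).$$
Here the $\tilde a_{r'}$ are the *settled values* of the higher terms of $Y$, defined in step 3.

3. *Test.* A block that has just read passes if $|\hat a_r|\ge\theta_r:=1/q_1+1/q_r$.
   - If it fails, drop it. Measure its $a(S_{r'})$ directly for all $r'\le r$ in the current lane, and use these as the settled values of its terms.
   - If it passes at a checkpoint, use $\hat a_r$ as the settled value of all its terms in this lane.

4. *Locate.* With $d$ measurements, obtain
$$Z=\sum_rq_r^4f_r(S_r),$$
summed over the blocks, in all lanes, that have just passed. Process these blocks in decreasing order of level. At level $r$, put
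$$Z_r=q_r^{-4}\Big(Z-\sum_{r'>r}q_{r'}^4\hat a_{r'}\hat c_{r'}\Big).$$
Choose $\hat c_r\in\{c_r(i):i\in S_r\}$ to minimize $\|Z_r-\hat a_r\hat c_r\|_\infty$. Set $S_{r+1}=\{i\in S_r:c_r(i)=\hat c_r\}$.

At the end, each surviving block returns the first index of $S_{R+1}$ and measures that coordinate.

The settled values in step 2 are available in time. Suppose $Y$ is written at tick $t$ in a lane with checkpoint $e$. A block that writes into $Y$ at level $r'>r$ is dropped or reaches the checkpoint by tick
$$t+\sum_{l=r'}^{e-1}2^{e-l}\le t+2^{e-r}-2.$$
The level-$r$ term is read at tick $t+2^{e-r}-1$.

### 2.2 Analysis

For $1\le r\le R$, call a block *$r$-regular* if it is zero or satisfies both of the following conditions.

**(R1)** Every $r$-cell $S$ has at most one index with $|u_i|\ge1/q_1$, and its leader $i$ satisfies
$$|a(S)-u_i|\le q_r^{-8},\qquad\|f_r(S)-u_ic_r(i)\|_\infty\le q_r^{-8}.$$

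**(R2)** For $1\le r'<r$, every $r'$-cell $S$ has $|a(S)|\le q_r^{1/2}$ and $\|f_{r'}(S)\|_\infty\le q_r^{1/2}$.

These conditions concern all cells, so they do not depend on the algorithm's adaptive choices.

**Lemma 5.** Every block is $r$-regular with probability at least $1-2q_r^{-1/4}$.

*Proof.* Except with probability $q_r^{-1/4}$, we have $\|u\|\le q_r^{1/4}$. Condition on such a value of $\nu$.

Call $i$ large if $|u_i|>q_r^{-18}$. There are at most $q_r^{37}$ large indices, so the probability that two of them share an $r$-cell is at most $q_r^{-6}$.

For the other indices, the fourth-moment bound in (1) is at most $q_r^{-35}$. Hence, except with probability $16(d+1)q_r^{-3}$, they contribute at most $q_r^{-8}/2$ in absolute value to every component of $(a(S),f_r(S))$, for every $r$-cell $S$. These two events imply (R1).

By the second-moment bound in (1), (R2) fails with probability at most $r(d+1)q_r^{-1/2}$. The four failure probabilities sum to at most $2q_r^{-1/4}$. ∎

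Call a block *$r$-good* if it is $r'$-regular for all $r\le r'\le R$. This fails with probability at most $3q_r^{-1/4}$. Define two events.

- $\mathcal A(j,r)$: at the tick when $j$ is scheduled to write at level $r$, every block scheduled to write at a level $r'$ is $\max\{r,r'\}$-good.
- $\mathcal B(j,r)$: at the tick when $j$ is scheduled to read at level $r$, every block $j'$ scheduled to read at a level $r'$ satisfies $\mathcal A(j',r')$ if $r'\ge r$, and is $r$-good if $r'<r$.

In particular, $\mathcal B(j,r)$ implies $\mathcal A(j,r)$. Since the timetable is deterministic, union bounds give
$$\Pr[\neg\mathcal A(j,r)]\le4rq_r^{-1/4}\le q_r^{-1/5},\qquad \Pr[\neg\mathcal B(j,r)]\le3q_r^{-1/5}\le q_r^{-1/6}.\tag{2}$$

**Lemma 6.** Suppose block $j$ reaches level $r$ alive, and let $i$ be the leader of $S_r$.

(a) On $\mathcal A(j,r)$, we have $|\hat a_r-u_i|\le q_r^{-6}$.

(b) On $\mathcal B(j,r)$, if the block passes its test, then $i\in S_{r+1}$.

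*Proof.* (a) At a checkpoint this follows from (R1). Otherwise, consider a term of $Y$ at a level $r'>r$. If its block is dropped in this lane, its settled value is exact.

If not, that block passes at the checkpoint $e$, and $\tilde a_{r'}=a(S_e)$. By (R1) at level $e$, the leader $i'$ of $S_e$ satisfies $|u_{i'}-\tilde a_{r'}|\le q_e^{-8}$, and hence $|u_{i'}|\ge1/q_1$. Since $S_e\subseteq S_{r'}$, (R1) at level $r'$ shows that $i'$ also leads $S_{r'}$. In both cases,
$$|a(S_{r'})-\tilde a_{r'}|\le2q_{r'}^{-8}.$$

The lower terms of $Y$ are bounded by (R2) at level $r$. Therefore
$$|\hat a_r-u_i|\le q_r^{-8}+q_r^{-7}\Big(\sum_{r'>r}2q_{r'}^{-1}+rq_{r-1}^7q_r^{1/2}\Big)\le q_r^{-6}.$$

(b) Consider the levels $l\ge r$ that take part in this locate step, and let $i_l$ be their leaders. By (a) and (R1),
$$\|f_l(S_l)-\hat a_lc_l(i_l)\|_\infty\le2q_l^{-6}.$$
Moreover, every participant below level $l$ is $l$-regular.

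We show by downward induction that $\hat c_l=c_l(i_l)$. If this holds above $l$, then
$$\|Z_l-\hat a_lc_l(i_l)\|_\infty\le q_l^{-4}\Big(\sum_{l'\ge l}2q_{l'}^{-2}+lq_{l-1}^4q_l^{1/2}\Big)\le q_l^{-3}.$$
For distinct labels $c$, the points $\hat a_lc$ are at $\ell_\infty$-distance at least $1/(q_1q_l)>2q_l^{-3}$. So the correct label is chosen. ∎

*Proof of Proposition 4.* Suppose that $\mathcal B(j,r)$ and $\mathcal B(j,r+1)$ hold and that block $j$ passes at level $r$. By Lemma 6 it keeps its leader, and
$$|\hat a_{r+1}|\ge\theta_r-q_r^{-6}-q_{r+1}^{-6}\ge\theta_{r+1}.\tag{3}$$
Thus it also passes at level $r+1$.

*Cost.* Dropping a block at level $r$ costs at most $r$ measurements. By (2) and (3), the expected cost of dropping is at most $1+\sum_{r\ge2}2rq_{r-1}^{-1/6}=O(1)$ per block. Preparation and output cost $O(d)$ per block.

Each lane is active for at most $b+2^H$ ticks, with at most two write measurements per tick. There are at most $b+p2^H$ ticks in all, with $d$ locate measurements each. The total is $O((K+p)b+Kp2^H)$.

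*Correctness.* Let $i$ be $q$-dominant in block $j$, and put $\beta=1/(5q)$. By Chebyshev's inequality, except with probability $25(d+1)/q^2\le1/(2q)$, the other indices contribute at most $\beta|u_i|$ to each component of $(a(S_0),f_0(S_0))$.

In the choice of $S_1$, the label of $i$ then has error at most $2\beta|u_i|$. Every other label has error at least $(5\beta(1-\beta)-2\beta)|u_i|>2\beta|u_i|$. Hence $i\in S_1$.

Except with probability $36/q_1^2$, we have $|u_i|\ge\|u\|/2\ge3/q_1$. Except with probability $2q_1^{-1/6}$, all the events $\mathcal B(j,r)$ hold. Then the block passes at level 1 by Lemma 6(a), passes all later tests by (3), and keeps $i$ by Lemma 6(b).

Finally, $q_{R+1}\ge N$. So $i$ shares its $(R+1)$-cell with another index with probability at most $Nq_{R+1}^{-80}\le q^{-79}$. The failure probabilities sum to at most $1/q$. ∎

**Corollary 7.** Let $N\ge4$. The guarantees of Proposition 4 can be achieved with

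(a) $q=320000$ and expected cost $O(b+(\log N)^{1/6})$;

(b) $q=10^6b$ and expected cost $O(b+b\Phi(b,N))$.

*Proof.* For (a), take $K=64$, $p=1$ and $H=\lceil\frac16\log\log N\rceil$.

For (b), put $\rho=\log\log N/\log(2b)$ and take
$$K=64\big\lceil\sqrt{2+\min\{b,\rho\}}\,\big\rceil,\qquad H=\lceil\tfrac12\log(2b)\rceil,\qquad p=\Big\lceil\frac{\log\log N}{H\log K}\Big\rceil.$$
Then $5000K\le q$, $K2^H=O(b)$ and $p\le1+4\Phi(b,N)$. Also $K=O(1+\Phi(b,N))$, because $\sqrt{2+t}=O(1+t/\log(2+t))$ for $t\ge0$. ∎

## 3. Proof of Theorem 2

We first hash to a dimension polynomial in $k/\varepsilon$ and identify the important buckets. Then we search inside them. A similar two-stage plan appears in [NSWZ18]. The next lemma uses the geometric reduction of sparsity from [GLPS12].

**Lemma 8.** Let $z\in\mathbb R^B$, $B\ge4$ and $s\ge3k$. With an expected $O(s+\log(2k)(\log B)^{1/6})$ measurements, one can find a set $D$ and the values $z_D$ so that the following holds. For each fixed $U\subseteq[B]$ with $|U|\le k$, with probability at least $0.99$,
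$$\|z_{U\setminus D}\|^2\le\frac{3k}{s}\|z_{[B]\setminus U}\|^2.$$

*Proof.* For $l=0,\dots,L=\lfloor\log_8k\rfloor$, put $s_l=\lceil s/2^l\rceil$. In stage $l$, hash the coordinates not yet found uniformly into $C_0s_l$ blocks, where $C_0$ is a large absolute constant. Apply Corollary 7(a), and add the returned coordinates to $D$. The cost is as stated.

For the analysis, put $\mu=\|z_{[B]\setminus U}\|$ and $V_0=U$. Define
$$U_l=\{i\in V_l:z_i^2>2^{l+1}\mu^2/s\},$$
and let $V_{l+1}$ be the part of $U_l$ not found in stage $l$. Call the indices in $V_l\setminus U_l$ abandoned. Let $\mathcal E_l$ be the event that $|V_{l'}|\le k8^{-l'}$ for all $l'\le l$.

On $\mathcal E_l$, the indices abandoned through stage $l$ have squared norm at most
$$\sum_{l'\ge0}k8^{-l'}2^{l'+1}\mu^2/s\le3k\mu^2/s\le\mu^2.$$
So the unfound coordinates outside $U_l$ have squared norm at most $2\mu^2$. Also $|U_l|\le s_l$.

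Each $i\in U_l$ has $z_i^2>2\mu^2/s_l$. A union bound over collisions with $U_l$ and Markov's inequality show that $i$ fails to be $q$-dominant with probability at most $(1+q^4)/C_0$. For large $C_0$, it is thus missed with conditional probability at most $10^{-3}$.

By induction, $\mathbb E[|V_{l+1}|\mathbf 1_{\mathcal E_l}]\le10^{-3(l+1)}k$. Hence
$$\Pr[\neg\mathcal E_{L+1}]\le\sum_{l\ge0}0.008^{l+1}<0.01.$$
On $\mathcal E_{L+1}$, the set $V_{L+1}$ is empty, so every index of $U\setminus D$ was abandoned. ∎

**The algorithm.** Put $\gamma=\varepsilon/(10^6k)$ and $B=\lceil\gamma^{-13}\rceil$. Choose a uniformly random map $h:[n]\to[B]$ and independent uniform signs $s_i$. Let $z_a=\sum_{h(i)=a}s_ix_i$. A measurement of $z$ is a measurement of $x$.

1. Apply Lemma 8 to $z$ with $s=\lceil300k/\varepsilon\rceil$.
2. Let $D'$ consist of the $\min\{k,|D|\}$ buckets in $D$ with largest $|z_a|$.
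3. Apply Corollary 7(b), with $b=k$ and $N=n$, to the blocks $h^{-1}(a)$ for $a\in D'$, adding empty blocks if needed. Output $x_J$, where $J$ is the set of returned coordinates.

The expected cost is $O(k/\varepsilon+k\Phi(k,n))$. Aborting at 100 times this bound makes it a worst-case bound and adds at most $0.01$ to the failure probability.

**Correctness.** Let $I$ index the $k$ largest entries of $x$. Put
$$\mu=\|x_{-k}\|,\qquad U=h(I),\qquad W=I\cup\{i:|x_i|>\gamma^3\mu\}.$$
Then $|W|\le2\gamma^{-6}$. Except with probability $5\gamma+0.01$, the following all hold.

1. The map $h$ is injective on $W$.
2. In every bucket, the signed sum over indices outside $W$ has absolute value at most $\gamma\mu$.
3. In every bucket meeting $W$, the coordinates outside $W$ have norm at most $\gamma^3\mu$.
4. $\|z_{[B]\setminus U}\|^2\le100\mu^2$.

Indeed, the first and third each fail with probability at most $2\gamma^{-12}/B$, by union bounds and Markov's inequality. The second fails with probability at most $(\gamma^6+3/B)/\gamma^4\le\gamma$, by (1). The fourth is Markov's inequality. If $\mu=0$, the last three hold trivially.

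Suppose also that Lemma 8 succeeds for $U$. Then
$$\|z_{D'}\|^2\ge\|z_{U\cap D}\|^2\ge\|z_U\|^2-\varepsilon\mu^2.\tag{4}$$
Consequently $\|z_{U\setminus D'}\|^2\le\|z_{D'\setminus U}\|^2+\varepsilon\mu^2\le101\mu^2$. Thus $|z_a|\le11\mu$ on the symmetric difference of $U$ and $D'$, which has at most $2k$ elements.

Let $x_a^*$ be the value of the coordinate of $W$ in bucket $a$, or zero if there is none. On the symmetric difference, $|z_a^2-(x_a^*)^2|\le23\gamma\mu^2$. So (4) gives
$$\sum_{a\in D'}(x_a^*)^2\ge\|x_I\|^2-(\varepsilon+46k\gamma)\mu^2.$$

Every $x_a^*$ with $|x_a^*|>\gamma\mu$ is $10^6k$-dominant in its bucket. With probability at least $1-10^{-6}$, all such coordinates with $a\in D'$ are returned. The others contribute at most $k\gamma^2\mu^2$ to the sum. Hence
$$\|x-x_J\|^2\le(1+\varepsilon+47k\gamma)\mu^2\le(1+\varepsilon)^2\mu^2.$$
The total failure probability is below $0.1$. ∎

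## 4. Proof of Theorem 3

We use two standard facts.

First, at least $k$ measurements are always needed. A Gaussian vector supported on the first $k$ coordinates must be recovered exactly. After fewer than $k$ measurements, its conditional law has no atoms.

Second, by Gram–Schmidt we may assume that the queries are orthonormal, without adding rounds. If $x=s+w$ with $w\sim N(0,I)$, then, given $s$, the answers $y$ of a deterministic algorithm have density
$$\prod_t\varphi\big(y_t-\langle v_t(y_{<t}),s\rangle\big).\tag{5}$$
Here $\varphi$ is the standard normal density. Given $s$ and $y$, the part of $w$ orthogonal to the queries is still standard Gaussian on that subspace.

### 4.1 The hard distribution

Put
$$\Lambda=\log\log n,\qquad\lambda=\log(2\min\{k,T\}),\qquad N=\lfloor n/k\rfloor.$$
Let the algorithm make $m_0\ge k$ measurements. We may assume that $n$ exceeds a large absolute constant and that $m_0\le k\Lambda$, since otherwise the theorem is immediate.

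Restrict to $kN$ coordinates, indexed by $[k]\times[N]$. As in [PW13, KP19], we plant spikes in Gaussian noise, and we make the spike values Gaussian too:
$$x=\kappa\sqrt N\sum_{j=1}^kg_je_{(j,\xi_j)}+w,\qquad\kappa=300Ck^2.$$
Here $\xi_j$ is uniform in $[N]$, $g_j\sim N(0,1)$ and $w\sim N(0,I)$, all independently. Fix the algorithm's coins so that it succeeds with probability at least $2/3$ on this distribution.

Except with probability $0.12$, we have $\|w\|\le5\sqrt{kN}$ and $\min_j|g_j|\ge1/(10k)$. Since $\|x_{-k}\|\le\|w\|$, a successful output is then within $10C\sqrt{kN}$ of $x-w$. Every spike has size at least $30Ck\sqrt N$. So with probability at least $1/2$, the largest entry of $\hat x$ in each block $j$ is at $\xi_j$. Call this event $\mathcal S$.

Add a final round that measures the $k$ guessed coordinates. Orthonormalize, and pad the last round so that there are exactly $m=m_0+k$ queries. Define
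$$A_{tj}=\kappa\sqrt N\,v_t(j,\xi_j).$$
The answers are $y=Ag+\zeta$, where the $\zeta_t$ are independent standard Gaussians. The entry $A_{tj}$ is a function of $\xi_j$ and $y_{<t}$.

Write $A^t$ for the first $t$ rows of $A$, with subscripts selecting columns. For $j\notin Q\subseteq[k]$, define the *gain* and the *precision*
$$G_j(t)=1+\|A^t_j\|^2,\qquad P_j^Q(t)=1+\min_{c\in\mathbb R^Q}\big(\|A^t_j-A^t_Qc\|^2+\|c\|^2\big).$$
Informally, the gain measures how well the queries have been aimed at $\xi_j$. The precision measures how well $g_j$ is determined when the unknown values $g_Q$ mask it.

Both quantities are nondecreasing in $t$. Also $1\le P_j^Q(t)\le G_j(t)$, and enlarging $Q$ cannot increase $P_j^Q(t)$. Solving the least-squares problem and taking a Schur complement gives, with $J=Q\cup\{j\}$,
$$P_j^Q(t)=1+(A_j^t)^\top\big(I+A^t_Q(A^t_Q)^\top\big)^{-1}A^t_j=\frac1{\big[(I+(A^t_J)^\top A^t_J)^{-1}\big]_{jj}}.\tag{6}$$

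On $\mathcal S$, each $e_{(j,\xi_j)}$ lies in the span of the queries. Hence
$$G_j(m)=1+\kappa^2N\ge N\quad\text{for all }j.\tag{7}$$

From now on, $Q$ is a uniformly random subset of $[k]$, independent of everything else. It is used only in the analysis.

### 4.2 There are few refinements

Say that a time interval $(s,t]$ *refines* $j\notin Q$ if $P_j^Q(t)\ge4G_j(s)$. Any interval containing it then also refines $j$.

**Lemma 9.** Fix $A$ and $s<t$. The expected number, over $Q$, of indices refined by $(s,t]$ is at most $2(t-s)$.

*Proof.* For $V\subseteq[k]$, let
$$J(V)=\{j\in V:P_j^{V\setminus\{j\}}(t)\ge4G_j(s)\}.$$
The bijection $(Q,j)\mapsto(Q\cup\{j\},j)$ shows that the expectation equals $2^{-k}\sum_V|J(V)|$. (This exchange is familiar from leverage-score sampling [CLM+15].) It suffices to bound the size of each $J=J(V)$.

Let $D=\operatorname{diag}(G_j(s))_{j\in J}$, and put
$$M_u=D^{-1/2}\big(I+(A^u_J)^\top A^u_J\big)D^{-1/2}.$$
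Then $\operatorname{tr}M_s=|J|$. By (6) and monotonicity in $Q$,
$$\operatorname{tr}M_t^{-1}=\sum_{j\in J}\frac{G_j(s)}{P_j^{J\setminus\{j\}}(t)}\le\frac{|J|}4.$$

The matrix $M_t-M_s$ has rank at most $t-s$. Each unit vector $z$ in its kernel satisfies
$$1\le(z^\top M_tz)^{1/2}(z^\top M_t^{-1}z)^{1/2}=(z^\top M_sz)^{1/2}(z^\top M_t^{-1}z)^{1/2}.$$
Sum over an orthonormal basis of the kernel and apply Cauchy–Schwarz:
$$|J|-(t-s)\le\big(\operatorname{tr}M_s\cdot\operatorname{tr}M_t^{-1}\big)^{1/2}\le|J|/2.\qquad∎$$

For $j\notin Q$, let $F_j$ be the largest number of disjoint intervals that refine $j$ and whose endpoints are ends of rounds. The next argument follows the information-transfer method of Pătraşcu and Demaine [PD06].

**Lemma 10.** $\mathbb E\sum_{j\notin Q}F_j\le4m\lambda$.

*Proof.* Fix the input, and hence the whole run. It has $M\le\min\{m,T+1\}$ nonempty rounds. Place a dyadic tree over the rounds, with nodes of height $h$ given by
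$$\{a2^h+1,\dots,(a+1)2^h\}\cap[M].$$
Call a node *branching* if both its children are nonempty. The *span* of a node is the interval from the end of its first round to the end of its last round.

Assign each interval counted by $F_j$ to the lowest node that contains the rounds of both its endpoints. This node is branching, and its span refines $j$. The interval contains the first round of the node's right child. So disjoint intervals for the same $j$ are assigned to distinct nodes.

It remains to count pairs consisting of a branching node and an index refined by its span. Spans at the same height are disjoint. By Lemma 9, each height contributes at most $2m$ pairs in expectation.

There are at most $m2^{1-h}$ branching nodes at height $h$, so that height also contributes at most $km2^{1-h}$. There are none if $h>\log(2T)$. The total is therefore at most
$$\min\{2m\log(2T),\ 2m\lfloor\log k\rfloor+4m\}\le4m\lambda.\qquad∎$$

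### 4.3 Gain requires precision

The next lemma bounds the total information about independent messages when each message is examined at its own random time.

**Lemma 11.** Let $\theta_1,\dots,\theta_b$ be independent, with laws $\pi_j$. Suppose that, given $\theta$, the vector $y\in\mathbb R^m$ has density $\prod_t\varphi(y_t-\sum_jX_{tj})$, where $X_{tj}$ is a function of $(\theta_j,y_{<t})$.

For $t\in[m+1]$, let $W_{tj}$ be a positive function of $(\theta_j,y_{<t})$, bounded away from $0$ and $\infty$, with $\int W_{tj}\,d\pi_j\le1$ for every $y_{<t}$. Let $\tau_j\in[m+1]$ be arbitrary functions of $(\theta,y)$, and put $U_t=\sum_{j:\tau_j>t}X_{tj}$. Then
$$\mathbb E\sum_j\ln W_{\tau_j,j}\le b\ln(m+1)+\sum_{t=1}^m\mathbb E\ln\big(4(1+U_t^2)\big).$$

*Proof.* Let $\psi(z)=1/(\pi(1+z^2))$ be the Cauchy density. We have $1+(z+u)^2\le2(1+z^2)(1+u^2)$ and $\sqrt{2\pi}(1+z^2)e^{-z^2/2}\le4$. It follows that
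$$\frac{\varphi(z)}{4(1+u^2)}\le\psi(z+u).$$
Split according to the value of $(\tau_j)$, apply this inequality, and drop the indicators. This gives
$$\mathbb E\,\frac{\prod_jW_{\tau_j,j}}{\prod_t4(1+U_t^2)}\le\sum_{(t_j)\in[m+1]^b}\int\prod_jW_{t_j,j}\prod_t\psi\Big(y_t-\sum_{j:t_j\le t}X_{tj}\Big)\,dy\prod_jd\pi_j.$$

Each integral on the right is at most one. To see this, integrate backwards in time: first the $\theta_j$ with $t_j=m+1$, then $y_m$, then the $\theta_j$ with $t_j=m$, and so on. When $\theta_j$ is integrated, the only remaining factor that depends on it is $W_{t_j,j}$. When $y_t$ is integrated, the only such factor is the $t$-th Cauchy density.

The right side is thus at most $(m+1)^b$. Take logarithms and apply Jensen's inequality. ∎

Let $\bar t$ be the last time in the round containing $t$, and set $\overline{m+1}=m$. For $L>0$ and $j\notin Q$, let $\tau_j(L)$ be the first $t\le m$ with $\ln P_j^Q(\bar t)>L$. If there is none, let $\tau_j(L)=m+1$. Define
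$$Z_t(L)=\max\{\ln P_j^Q(\bar t):j\notin Q,\ \ln P_j^Q(\bar t)\le L\},$$
where the maximum of the empty set is $0$.

**Lemma 12.** For every $L>0$,
$$\mathbb E\sum_{j\notin Q}\ln G_j\big(\overline{\tau_j(L)}\big)\le m\sqrt{\ln N}+\sum_{t=1}^m\mathbb E Z_t(L).$$

*Proof.* Condition on $Q$ and $\xi_Q$, but not on $g_Q$. For $j\notin Q$, let $\theta_j=(\xi_j,g_j)$. We treat the spikes in $Q$ as noise and whiten that noise.

Factor $I+A_QA_Q^\top=\Gamma\Gamma^\top$, with $\Gamma$ lower triangular and positive on the diagonal. The first $t$ rows of $\Gamma$ and of $\Gamma^{-1}$ depend only on $y_{<t}$. Put $\tilde y=\Gamma^{-1}y$ and $\tilde A=\Gamma^{-1}A$.

For fixed $y$ and $\xi$, the matrix $A$ is fixed. Integrating (5) over $g_Q$ therefore shows that, given $\theta$, the density of $y$ is
$$\prod_t\Gamma_{tt}^{-1}\,\varphi\Big(\tilde y_t-\sum_{j\notin Q}\tilde A_{tj}g_j\Big).$$
Now $\tilde y_t$ equals $y_t/\Gamma_{tt}$ plus a function of $y_{<t}$. Thus $y_{<t}$ and $\tilde y_{<t}$ determine each other. Changing variables one at a time shows that $\tilde y$ satisfies the hypothesis of Lemma 11, with $X_{tj}=\tilde A_{tj}g_j$. By (6),
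$$P_j^Q(t)=1+\sum_{u\le t}\tilde A_{uj}^2.\tag{8}$$

Take $W_{tj}=G_j(\bar t)/(1+\kappa^2m)$. The queries through time $\bar t$ are determined by $y_{<t}$ and have unit norm. Hence $W_{tj}$ is a function of $(\xi_j,\tilde y_{<t})$, and its average over a uniform $\xi_j$ is at most one.

Take $\tau_j=\tau_j(L)$. If $\tau_j>t$, then (8) gives $\tilde A_{tj}^2\le e^{Z_t(L)}$. So $U_t^2\le k\|g\|^2e^{Z_t(L)}$, and
$$\mathbb E\ln(1+U_t^2)\le\ln(1+k^2)+\mathbb EZ_t(L).$$

Apply Lemma 11 and average over the conditioning. Since $k\le m$, we obtain the claim with $\sqrt{\ln N}$ replaced by
$$\ln(m+1)+\ln(1+\kappa^2m)+\ln(4(1+k^2)).$$
This is $O((\ln n)^{1/3})$, and hence at most $\sqrt{\ln N}$ for large $n$. ∎

### 4.4 Completing the proof

Set
$$K=2+\min\{k,\Lambda/\lambda\},\qquad L_r=K^r\sqrt{\ln N},\qquad R=\lfloor\log_K\sqrt{\ln N}\rfloor-1.$$
For large $n$, we have $L_{R+1}\le\ln N$ and $1\le\Lambda/(4\log K)\le R\le\Lambda$.

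For $j\notin Q$ and $0\le r\le R$, put $t_{jr}=\overline{\tau_j(L_r)}$. Call the pair $(j,r)$ *exceptional* if $\ln G_j(t_{jr})>L_{r+1}/2$. Let $E$ be the number of exceptional pairs.

For every $t$,
$$\sum_{r=0}^R\frac{Z_t(L_r)}{L_r}\le\min\{R+1,2k\}.$$
Indeed, each term is at most one. Also, the terms whose maximum is attained by a given $j$ sum to at most two, because the $L_r$ grow geometrically. Markov's inequality and Lemma 12 now give
$$\mathbb EE\le\sum_{r=0}^R\frac2{KL_r}\Big(mL_0+\sum_t\mathbb EZ_t(L_r)\Big)\le\frac{2m}K\big(2+\min\{R+1,2k\}\big)\le\frac{8m\min\{R,k\}}K.$$
Either $K\ge k$, or $K\ge\Lambda/\lambda\ge R/\lambda$. In both cases,
$$\mathbb EE\le8m\lambda.\tag{9}$$

Suppose that $\mathcal S$ holds, that $r<R$, and that neither $(j,r)$ nor $(j,r+1)$ is exceptional. Then $\tau_j(L_{r+1})\le m$, since otherwise (7) would make $(j,r+1)$ exceptional. Hence
$$P_j^Q(t_{j,r+1})>e^{L_{r+1}}\ge4e^{L_{r+1}/2}\ge4G_j(t_{jr}).$$
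Since $P_j^Q\le G_j$, the interval $(t_{jr},t_{j,r+1}]$ is nonempty, and it refines $j$. For fixed $j$, these intervals are disjoint. Each exceptional pair rules out at most two of them, so
$$\sum_{j\notin Q}F_j\ge\mathbf 1_{\mathcal S}\,R\,(k-|Q|)-2E.$$

The event $\mathcal S$ is independent of $Q$ and has probability at least $1/2$. Taking expectations and using Lemma 10 and (9), we get
$$4m\lambda\ge kR/4-16m\lambda.$$
Therefore
$$m_0\ge\frac m2\ge\frac{kR}{160\lambda}\ge\frac{k\Lambda}{640\,\lambda\log K}.$$
This is Theorem 3. ∎

## 5. The dependence on accuracy

The next bound is essentially that of [ACD13]. We include a proof that covers the exact parameter range we need and allows non-sparse outputs.

**Lemma 13.** If $\sqrt{k/n}\le\varepsilon\le1$, then $m^*(n,k,\varepsilon)=\Omega(k/\varepsilon)$.

*Proof.* Since $m^*\ge k$, we may assume $\varepsilon\le1/10$. Then $N=\lfloor n/k\rfloor\ge1/(2\varepsilon^2)\ge50$. On $[k]\times[N]$, take
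$$x=s+w,\qquad s=\alpha\sum_j\beta_je_{(j,\xi_j)},\qquad\alpha^2=10^6\varepsilon N.$$
The $\beta_j$ are fair bits, the $\xi_j$ are uniform, and $w\sim N(0,I)$, all independently. Suppose that a deterministic algorithm succeeds with probability at least $2/3$ using $m$ orthonormal queries, where $1\le m\le10^{-8}k/\varepsilon$. Let $\hat\xi_j$ maximize $|\hat x|$ in block $j$.

Fix the spikes outside block $j$. Let $\mathsf P_0$ be the law of the answers when block $j$ has no spike, and $\mathsf P_i$ the law when its spike is at $i$. By (5),
$$\mathrm{KL}(\mathsf P_0\|\mathsf P_i)=\frac{\alpha^2}2\,\mathbb E_{\mathsf P_0}\sum_tv_t(j,i)^2.$$
Since $\Pr[\beta_j=0]=1/2$, the average of this quantity over $i$, $j$ and the other spikes is at most $\alpha^2m/(kN)\le0.01$. Pinsker's inequality gives
$$\frac1k\sum_j\Pr[\hat\xi_j=\xi_j\mid\beta_j=1]\le\frac1N+\sqrt{0.005}<0.1.$$

So at least $0.45k$ spikes are missed in expectation, and at least $k/20$ are missed with probability at least $0.4$. Each missed spike contributes at least $\alpha^2/2$ to $\Delta^2:=\|s-\hat x\|^2$. Thus, with probability at least $0.4$,
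$$\Delta^2\ge25000\,\varepsilon kN.\tag{10}$$

Let $u=(s-\hat x)/\Delta$, or $u=0$ if $\Delta=0$. Splitting $w$ into its measured and unmeasured parts gives $\mathbb E\langle w,u\rangle^2\le m+1$. With probability at least $0.98$, we therefore have both $\|w\|^2\le100kN$ and $\langle w,u\rangle^2\le200m$.

Success implies $\|w+\Delta u\|^2\le(1+3\varepsilon)\|w\|^2$. So with probability at least $2/3-0.02>0.6$,
$$\Delta^2\le6\varepsilon\|w\|^2+4\langle w,u\rangle^2\le600\varepsilon kN+800m\le2200\,\varepsilon kN.$$
This contradicts (10). ∎

*Proof of Theorem 1.* Put $\varepsilon_0=\sqrt{k/n}$.

*Lower bound.* Lemma 13 and monotonicity in $\varepsilon$ give $\Omega(\min\{k/\varepsilon,\sqrt{kn}\})$. If $k\le\exp((\ln n)^{1/3})$, Theorem 3 with $C=2$ and $T=\infty$ gives $\Omega(k\Phi(k,n))$. For larger $k$ we have $\Phi(k,n)=O(1)$, so the bound $m^*\ge k$ suffices.

*Upper bound.* For $\varepsilon\ge\varepsilon_0$, use Theorem 2. For $\varepsilon<\varepsilon_0$, put $D=\lceil100\sqrt{kn}\rceil$. If $D\ge n$, measure every coordinate.

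Otherwise, run Theorem 2 with accuracy $\varepsilon_0$ to obtain $\hat x$. Then measure the projection $\Pi$ of $x-\hat x$ onto a uniformly random $D$-dimensional subspace, and output $\hat x+\Pi(x-\hat x)$.

The fraction of the squared error removed has a beta distribution with mean $D/n$ and variance at most $2D/n^2$. By Chebyshev's inequality, it is at least $50\varepsilon_0$ except with probability $8/D\le0.08$. With probability at least $0.82$, the final squared error is therefore at most
$$(1-50\varepsilon_0)(1+3\varepsilon_0)\|x_{-k}\|^2\le\|x_{-k}\|^2.$$
The cost is $O(\sqrt{kn}+k\Phi(k,n))$. ∎
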